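# Derived equivalences, p-adic volumes, and the Hodge numbers of fivefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Kontsevich's conjecture on the derived invariance of Hodge numbers for all smooth projective fivefolds. In every dimension $n$ we prove it for varieties of Kodaira dimension at least $n-2$ or Albanese dimension at least $n-1$, and in these cases we also show that zeta functions agree at almost all primes. There are two main ingredients. First, every derived equivalence is generically an equivalence between Calabi–Yau fibrations over a common base. Second, derived equivalent K3 surfaces have equal $p$-adic volumes when $p$ is large. The latter also answers a question of Hassett and Tschinkel on rational points, over $\mathbb C((t))$ and over $p$-adic fields with $p$ large.

## 1. Introduction

At the end of their paper on symmetric and exterior powers of categories, Ganter and Kapranov ask whether the Witten genus of a variety $X$ can be recovered from $D^b(X)$ [GK, §7.3]. The underlying problem is to decide which genera and cohomological invariants the derived category determines. It is open already for the $\chi_y$-genus, the constant term of the complex elliptic genus. Its standard form is a conjecture attributed to Kontsevich: *derived equivalent smooth projective complex varieties have the same Hodge numbers.* Orlov's conjecture on motives [Or] predicts equal zeta functions as well.

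### Previous results

* **Low dimension.** Kontsevich's conjecture is known in dimension at most $4$. Dimension $3$ is due to Popa and Schnell [PS]. Dimension $4$ was completed in 2026 by combining work of Abuaf with the invariance of the signature, reported by Antieau; see the account in [Ab1]. Honigs proved equality of zeta functions in dimension at most $3$ [Ho].
* **Fivefolds.** Abuaf proved the conjecture for fivefolds with trivial canonical bundle [Ab1]. For arbitrary fivefolds, his results [Ab1, Ab2] give every Hodge number except $h^{1,1}$ and $h^{2,2}$.
* **Arbitrary dimension.** If $K_X$ or $-K_X$ is big, derived equivalence implies K-equivalence [Kaw], and motivic or $p$-adic integration applies. The conjecture is also known for hyperkähler varieties [Ta] and for direct factors of holomorphic symplectic varieties [Ab2]. For varieties of maximal Albanese dimension, the numbers $h^{0,q}$ are invariant [CP].
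* **Rational points.** Hassett and Tschinkel asked whether the existence of a rational point is a derived invariant of K3 surfaces. They treated good and ADE reduction over $p$-adic fields [HT1], and certain isotrivial surfaces over $\mathbb C((t))$ [HT2].

### New results

**Theorem A.** *Derived equivalent smooth projective complex fivefolds have the same Hodge numbers.*

**Theorem B.** *Let $X,Y$ be derived equivalent smooth projective complex $n$-folds. Assume one of the following:*

1. *$c_1(X)^{n-2}\neq0$ in $H^{*}(X,\mathbb Q)$;*
2. *$K_X$ or $-K_X$ has Iitaka dimension at least $n-2$;*
3. *the Albanese image of $X$ has dimension at least $n-1$.*

*Then $h^{i,j}(X)=h^{i,j}(Y)$ for all $i,j$. Moreover, let $k$ be a finitely generated field of definition of $X$, $Y$ and the equivalence. Then there are models over a finitely generated ring $R$ with fraction field $k$ such that $\#X(\mathbb F_q)=\#Y(\mathbb F_q)$ for every homomorphism $R\to\mathbb F_q$.*

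The next theorem holds for every derived equivalence. Results of this kind for the canonical and Albanese fibrations appear in [To, LO]. Here the fibration is constructed from the equivalence itself.

**Theorem C.** *Let $\Phi:D^b(X)\to D^b(Y)$ be an equivalence of smooth projective varieties over $k\subset\mathbb C$. There are a smooth projective variety $B$, dense open subsets $B^0,X^0,Y^0$, and smooth projective morphisms $f_X:X^0\to B^0$, $f_Y:Y^0\to B^0$ with connected fibres, such that:*

1. *$\Phi$ restricts to a $B^0$-linear equivalence $D^b(X^0)\to D^b(Y^0)$;*
2. *the fibres have torsion canonical bundle;*
3. *on resolutions of $X\dashrightarrow B$ and $Y\dashrightarrow B$, the pullbacks of $K_X$ and $K_Y$ are $\mathbb Q$-linearly equivalent to the pullbacks of one and the same $\mathbb Q$-divisor $L$ on $B$.*

**Theorem D.** *Let $F,F'$ be derived equivalent K3 surfaces over a field $K$. Then $F(K)\ne\emptyset$ if and only if $F'(K)\neq\emptyset$ in each of the following cases:*

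1. *$K$ is $p$-adic, both surfaces have polarizations of degree at most $D$, and $p$ exceeds a bound depending only on $D$;*
2. *$K=\mathbb C((t))$.*

*In case 1, corresponding $2$-forms give $F(K)$ and $F'(K)$ the same volume.*

The proof of Theorem D passes through symmetric powers. We first show that certain large Hilbert schemes of points of $F$ and $F'$ have equal volumes (§4). These volumes obey a $p$-adic analogue of the product formula [GK, (6.1.1)], with field extensions in place of cycles. A maximum principle over all finite extensions of $K$ then recovers the volume of the surface (§5). No classification of degenerations is needed.

The use of $p$-adic integration to compare varieties goes back to Batyrev [Bat], and its combination with Tate duality to Groechenig, Wyss and Ziegler [GWZ]. The preprints [Ab1, Ab2] are used only in the last step of Theorem A. We do not prove Kontsevich's conjecture in general, nor the invariance of the higher coefficients of the elliptic genus.

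## 2. Conventions and standard facts

Projective varieties are geometrically connected, and equivalences are of Fourier–Mukai type. A $p$-adic field is a finite extension $K$ of $\mathbb Q_p$, with normalized absolute value $|\cdot|_K$. A *volume form* is a nowhere vanishing form of top degree. For a smooth variety $V$ with volume form $\omega$, put
$$\operatorname{vol}_K(V,\omega)=\int_{V(K)}|\omega|.$$
This is positive exactly when $V(K)\ne\emptyset$. Proper closed subvarieties have measure zero.

**(F1) Matched forms.** Let $V\to S$ be smooth of relative dimension $d$. The kernel $\Delta_*\omega_{V/S}^{-1}[-d]$ is the inverse dualizing bimodule of the $S$-linear dg category $\operatorname{Perf}(V)$, so it is intrinsic to that category. An $S$-linear equivalence from $V$ to $V'$ with kernel $P$ therefore gives a canonical isomorphism
$$\sigma:P\otimes\omega_{V/S}\xrightarrow{\sim}P\otimes\omega_{V'/S}.$$
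It induces a bijection $\theta\mapsto\theta'$ between relative $m$-canonical forms, characterized by $\sigma^m\circ\theta=\theta'$ as morphisms out of $P$. We call $\theta$ and $\theta'$ *matched*. One is nowhere vanishing if and only if the other is. The construction is compatible with base change, with restriction to corresponding open sets, and with $\omega_V=\omega_{V/S}\otimes\omega_S$ when $S$ is smooth.

**(F2) Traces and periods.** For projective varieties over a field, $\sigma$ expresses the uniqueness of the Serre functor. So an equivalence preserves the Serre traces on $\operatorname{Ext}^d(E,E)$ defined by matched volume forms $\omega,\omega'$. Over $\mathbb C$, the cohomological transform is a real isometry for the Mukai pairing and sends $\omega$ to $\pm\omega'$ [Că; MS, Theorem 1.2]. In particular $\int_{V(\mathbb C)}|\omega|^2=\int_{V'(\mathbb C)}|\omega'|^2$.

**(F3) Lichtenbaum–Tate duality** [Li, vH]. Let $V$ be smooth and projective over a $p$-adic field $K$. Let
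$$\operatorname{ob}:\operatorname{Pic}_V(K)\to\operatorname{Br}K=\mathbb Q/\mathbb Z$$
be the obstruction to representing a point by a line bundle on $V$. On $\operatorname{Pic}^0_V(K)$ it is, up to sign, the Tate pairing with the class of the Albanese torsor. So it vanishes there if and only if that torsor has a $K$-point. We use this for curves and for torsors under abelian varieties.

## 3. Every equivalence is generically Calabi–Yau

We first work over $\mathbb C$. Let $P$ be the kernel of $\Phi$, and let $W\subset X\times Y$ be its support, which is also the support of the inverse kernel. For $T\subset X$ put $W(T)=\operatorname{pr}_Y(W\cap(T\times Y))$, and similarly for $T\subset Y$.

The set $W(x)$ is the support of the indecomposable object $\Phi(\mathcal O_x)$, so it is nonempty and connected [Hu1, §6.1]. Hence $W$ takes connected closed sets to connected closed sets.

Define closed symmetric relations $\Sigma_j\subset X\times X$ by $\Sigma_j(x)=W^{2j}(x)$. Their union is an equivalence relation, whose classes we call *leaves*. The same construction applies to $Y$, and $W$ gives a bijection between the leaves of $X$ and those of $Y$.

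Call a closed subset *K-trivial* if the canonical bundle has degree zero on every curve in it.

**Lemma 3.1.** *Let $\nu:Z\to W$ be a resolution of an irreducible component. For some $r>0$ there is an isomorphism $\iota:\nu^*\omega_X^r\to\nu^*\omega_Y^r$ such that $\iota^m(\theta^r)=\theta'^r$ for all matched $m$-canonical forms on corresponding open sets. In particular, $W$ takes K-trivial sets to K-trivial sets.*

*Proof.* This is Kawamata's argument [Kaw]. Choose a cohomology sheaf $\mathcal H$ of $P$ such that $\nu^*\mathcal H$ has rank $r>0$. Pull back the isomorphism $\mathcal H\otimes\omega_X\cong\mathcal H\otimes\omega_Y$ induced by $\sigma$, and take determinants. Every curve in $W$ is dominated by a curve in some $Z$, so $K_X$ and $K_Y$ have the same degree on it. This gives the last assertion. ∎

The next lemma adapts Campana's quotient construction [Cam].

**Lemma 3.2.** *Some dense open subset of $X$ admits a smooth projective morphism whose fibres are leaves.*

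*Proof.* Consider irreducible closed subvarieties $B$ of the Chow variety of $d$-cycles on $X$ with the following properties: the general member is integral, the supports $F_b$ cover $X$, and $F_b\times F_b\subset\Sigma_j$ for some $j$ independent of $b$. Such a family exists for $d=0$. Choose one with $d$ maximal. Let $\mathcal U\subset B\times X$ be the universal support and $u:\mathcal U\to X$ the projection. Put
$$B_j(x)=\operatorname{pr}_B\bigl(u^{-1}\Sigma_j(x)\bigr).$$

By maximality and countability, a very general $x$ lies on no integral subvariety $G$ of dimension $d+1$ with $G\times G\subset \Sigma_j$ for some $j$. We deduce:

(∗) If $x$ is very general, $x\in F_b$, and $F_b$ is integral, then $b$ is an isolated point of every $B_j(x)$.

Indeed, the members parametrized by an irreducible curve in $B_j(x)$ through $b$ would sweep out such a $G$.

By (∗), $u$ is generically finite. Suppose $(b,x)$ and $(b',x)$ lie over a very general $x$. Then $u$ has a local analytic section through $(b',x)$. Its $B$-component maps $F_b$ into $B_j(x)$ for large $j$, so by (∗) it is constant on $F_b$ near $x$. Thus $F_b$ and $F_{b'}$ share an open subset, and $b=b'$. Hence $u$ is birational.

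By Zariski's theorem $u$ has connected fibres. So $B_j(x)$ is connected, and (∗) gives $B_j(x)=\{b\}$. Therefore
$$u^{-1}(\Sigma_1(F_b))=\{b\}\times F_b$$
for very general $b$. This condition is constructible, so it holds on a dense open subset $B^0$. There $F_b$ is a leaf, and $u$ maps $\mathcal U|_{B^0}$ bijectively, hence isomorphically, onto an open subset of $X$. Finally, shrink $B^0$ using generic smoothness. ∎

**Proof of Theorem C.** Apply Lemma 3.2 to $X$ and to $Y$. The bijection between unions of leaves preserves closed sets, hence also open sets. So we may assume $W(X^0)=Y^0$. The image of $W$ in the product of the two bases is the closed graph of a bijection. After shrinking, it identifies both bases with a smooth affine variety $B^0$. These fibrations are canonical as rational maps to Chow varieties, so they descend to $k$.

(1) The kernel restricts to an equivalence $\operatorname{Perf}(X^0)\simeq\operatorname{Perf}(Y^0)$. Put $A=\mathcal O(B^0)$. Both categories have $HH^{<0}=0$ and $HH^0=A$. The induced automorphism of $A$ is the identity, because $\Phi(\mathcal O_x)$ is supported over $f_X(x)$.

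An $A$-linear structure on a dg category is an $E_2$-map from $A$ to its Hochschild cochains [Lu, §§4.8.5, 5.3.1]. When $HH^{<0}=0$, this is the same as a ring homomorphism $A\to HH^0$. So the equivalence is $A$-linear, and by [BFN] it has a kernel on $X^0\times_{B^0}Y^0$.

(2) A fibre equals $\Sigma_j(x)$ for large $j$, so it is K-trivial by Lemma 3.1. Its normal bundle is trivial. Its canonical bundle is therefore numerically trivial, and hence torsion [Be1]. Let $m$ be its order. After shrinking $B^0$, there are matched nowhere vanishing $m$-canonical forms $\theta$ on $X^0$ and $\theta'$ on $Y^0$.

Before proving (3) we record a consequence of Lemma 3.1. Let $\mathbb K\supset k$ be an algebraically closed non-archimedean valued field. Suppose that $X$, $Y$, the varieties $Z$, their maps and the isomorphisms $\iota$ have smooth proper models over its valuation ring. These models define norms on the canonical bundles. Lemma 3.1 gives $\|\theta\|(x)=\|\theta'\|(y)$ for $(x,y)\in W(\mathbb K)$ over $B^0$. Since the fibres are leaves, there is one function $\lambda$ on $B^0(\mathbb K)$ with
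$$\|\theta\|=\lambda\circ f_X,\qquad\|\theta'\|=\lambda\circ f_Y.\tag{3.1}$$

(3) Choose a multisection of $f_X$, finite étale of degree $N$ over $B^0$ after shrinking. By flattening and resolution, it extends to a normal projective variety $T$ that maps to $X$ and is finite over a smooth compactification $B$ of $B^0$. Let $D$ be the norm to $B$ of the pullback of $\operatorname{div}\theta$ to $T$, and put $L=D/mN$.

Apply (3.1) to the field of complex Puiseux series. It shows that along any arc of $X$ with generic point in $X^0$, the order of $\theta$ equals the order of $mL$ along the image arc in $B$. The same holds for $\theta'$. Now test on arcs transversal to each prime divisor of the two resolutions. The pullbacks of $\operatorname{div}\theta$ and $\operatorname{div}\theta'$ are then seen to be the pullbacks of $mL$. ∎

## 4. Hilbert schemes of derived equivalent K3 surfaces

A volume form $\omega$ on a K3 surface $F$ induces one on the Hilbert scheme $F^{[g]}$, corresponding to $\omega\boxtimes\dots\boxtimes\omega$ on $F^g$. We always use this form.

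**Proposition 4.1.** *Let $F,F'$ be derived equivalent K3 surfaces over a $p$-adic field $K_0$, with matched volume forms. There is an integer $h\ge1$ such that*
$$\operatorname{vol}_K(F^{[g]})=\operatorname{vol}_K(F'^{[g]})$$
*for every finite extension $K/K_0$ and every $g=hj^2+1$ with $j\geq1$.*

The first ingredient is a form of the $\chi$-independence of [GWZ, COW], combined with Beauville's birational model of the Hilbert scheme [Be2].

Let $\mathcal O(C)$ be a very ample line bundle on a K3 surface $F$ over a $p$-adic field $K$. Let $J^e$ be the relative Picard scheme of degree $e$ over the smooth members of $|C|$. It is a moduli space of sheaves on $F$, so the Yoneda product and the Serre trace give it a symplectic form. Let $\Omega$ be the Pfaffian volume form.

**Lemma 4.2.** *If the genus $g$ of $C$ is odd, then for every $e$*
$$\int_{J^e(K)}\exp(2\pi i\operatorname{ob})\,|\Omega|=\operatorname{vol}_K(F^{[g]}).$$

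*Proof.* At a line bundle $M$ on a smooth member $D$, the tangent space is an extension
$$0\to H^1(\mathcal O_D)\to\operatorname{Ext}^1_F(M,M)\to H^0(N_D)\to0.$$
The subspace is isotropic. It pairs with the quotient by Serre duality, using $\omega$ to identify $N_D$ with $\omega_D$. Local coordinates $b_1,\dots,b_g$ on $|C|$ thus determine a basis $\eta_1,\dots,\eta_g$ of $H^0(\omega_D)$. Viewing the $\eta_i$ as invariant forms on $\operatorname{Pic}^e_D$, we have
$$\Omega=\pm\, db_1\wedge\dots\wedge db_g\wedge\eta_1\wedge\dots\wedge\eta_g.$$

A general set of $g$ points lies on a unique member of $|C|$, and this gives a birational map $F^{[g]}\dashrightarrow J^g$. It preserves the volume forms up to sign. Indeed, on the variety of tuples $(D,x_1,\dots,x_g)$ both pull back to $\pm\det(\eta_i(x_j))\,db_1\cdots db_g$.

Over $\mathbb C$, the integral of $|\Omega|^2$ is independent of $e$, and so is finite. Hence $\Omega$ extends regularly to a smooth compactification of $J^e$, and our $p$-adic integral converges absolutely. We compute it fibre by fibre. Note that $\gcd(g,2g-2)=1$.

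Suppose $\operatorname{Pic}^1_D(K)=\emptyset$. By (F3), $\operatorname{ob}$ is a nontrivial character of $\operatorname{Pic}^0_D(K)$, so the fibre integral is zero. Also $\operatorname{Pic}^g_D(K)=\emptyset$, because the canonical class has degree prime to $g$.

Suppose $\operatorname{Pic}^1_D(K)\ne\emptyset$. Then all $\operatorname{Pic}^e_D(K)$ are nonempty and have the same volume. The set $\operatorname{Pic}_D^g(K)$ is Zariski dense and $\operatorname{Sym}^gD\to\operatorname{Pic}^g_D$ is birational. So $D$ has a zero-cycle of degree $g$, hence one of degree $1$, and $\operatorname{ob}=0$.

In both cases the fibre integral is the volume of $\operatorname{Pic}_D^g(K)$. The total is therefore $\operatorname{vol}_K(J^g)=\operatorname{vol}_K(F^{[g]})$. ∎

**Proof of Proposition 4.1.** We use Mukai's theory of moduli of sheaves and the Torelli theorem, as presented in [Hu2, Chs. 7, 8, 10, 16].

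*Step 1: a normal form for $F'$.* Fix an isomorphism $\overline K_0\cong\mathbb C$, and let $\mathrm N$ be the Galois-invariant part of the geometric Néron–Severi group of $F$. The class of a point of $F'$ corresponds to an isotropic Mukai vector $v=(r,H,s)\in\mathbb Z\oplus\mathrm N\oplus\mathbb Z$. The class of $\mathcal O_{F'}$ gives a vector of this lattice pairing to $\pm1$ with $v$.

We modify $v$ by Galois-equivariant Hodge isometries of three kinds: the sign change, the reflection $(r,H,s)\mapsto(-s,H,-r)$, and $\exp(\ell)$ for $\ell\in\mathrm N$. First arrange $r>0$. The isometry $\exp(\ell)$ changes $H$ to $H+r\ell$, and changes $s$ to $s+H\cdot\ell$ modulo $r$. Since $r$, $s$ and $H\cdot\mathrm N$ generate $\mathbb Z$, we can arrange that $\gcd(r,s)=1$ and that $H$ is ample. Then $H^2=2rs$.

Rank and Euler characteristic are now coprime. So the moduli space $\mathcal M$ of $H$-semistable sheaves of class $v$ consists of stable sheaves, and is a K3 surface over $K_0$. Mukai's isometry $v^\perp/v\cong H^2(\mathcal M)$ gives a Galois-equivariant Hodge isometry $H^2(F')\cong H^2(\mathcal M)$. By (F2), it takes $\omega'$ to Mukai's form on $\mathcal M$, up to sign.

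There is a unique sign and Weyl group element correcting this isometry to one that preserves ample cones. By uniqueness, the corrected isometry is still Galois-equivariant. By Torelli it comes from a unique isomorphism, which therefore descends to $K_0$. So we may assume that $F'=\mathcal M$, with Mukai's form.

*Step 2: reduction to Picard rank one.* Embed $F$ by a multiple of $H$ defined over $K_0$. Let $S$ be a smooth, geometrically irreducible neighbourhood of $[F]$ in the Hilbert scheme, defined over a number field $k_0\subset K_0$ and carrying a relative volume form. The relative moduli space with vector $v$ is smooth and projective over $S$.

For fixed $K$ and $g$, both volumes in the proposition are continuous functions on $S(K_0)$. By Baire's theorem, the points of $S(K_0)$ that are generic over $k_0$ are dense. It suffices to prove the proposition at these points, with $h$ independent of the point.

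From now on, let $F,F'$ denote the generic fibres over $\kappa=k_0(S)$. Both have geometric Picard rank one. We make all choices over $\kappa$.

*Step 3: a birational map of relative Picard schemes.* Over $\bar\kappa$ there is a universal sheaf $\mathcal E$ on $F\times F'$. It gives an equivalence $\Psi$ matching the volume forms up to sign. Each Galois conjugate of $\mathcal E$ is a twist of $\mathcal E$ by a line bundle from $F'$. Galois acts trivially on both Picard groups, so comparing determinants shows that this line bundle is trivial. The simple sheaf $\mathcal E$ thus has a descent obstruction $\alpha\in\operatorname{Br}\kappa$.

Fix $y\in F'$. By the Mehta–Ramanathan theorem, $\mathcal E_y$ restricts to a semistable bundle on some smooth curve in a multiple of $|H|$. By Faltings [Fa], for every semistable bundle $V$ on a curve there is a nonzero semistable bundle $M$ with $H^*(V\otimes M)=0$. We obtain a semistable one-dimensional sheaf $M$ on $F$ with
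$$R\Gamma(F,M\otimes^L\mathcal E_y)=0.\tag{4.1}$$
By Riemann–Roch its Mukai vector is $w=(0,aH,-2as)$ for some $a>0$. Direct sums show that (4.1) defines a nonempty open substack of the stack $\mathfrak M(jw)$ of semistable sheaves, for every $j\ge1$.

We claim that for $M$ in this substack, $M'=\Psi(M)[1]$ is a semistable one-dimensional sheaf.

The sheaf $M$ is the cokernel of an injection of vector bundles of equal rank. This injection stays injective after tensoring with any of the torsion-free sheaves $\mathcal E_{z}$, $z\in F'$. So all derived fibres of $\Psi(M)$ lie in degrees $0$ and $1$, and by (4.1) the general one vanishes. Locally, $\Psi(M)$ is thus a generically invertible map of vector bundles. Hence $M'$ is a pure sheaf of dimension one.

For general $x\in F$, the object $\mathcal E_x=\Psi(\mathcal O_x)$ is a torsion-free sheaf. This is because $\mathcal E$ has projective dimension at most one and is locally free outside a set of dimension at most two. If also $x\notin\operatorname{Supp}M$, then $R\operatorname{Hom}(\mathcal E_x,M')=0$. For a subsheaf $M''\subset M'$ we get $\operatorname{Hom}(\mathcal E_x,M'')=0$ and $\operatorname{Ext}^2(\mathcal E_x,M'')=\operatorname{Hom}(M'',\mathcal E_x)^*=0$. Therefore
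$$r\chi(M'')-c_1(\mathcal E_x)\cdot c_1(M'')=\chi(\mathcal E_x,M'')\le0,$$
with equality for $M''=M'$. In Picard rank one this is semistability, which proves the claim.

Let $w'$ be the image of $w$ under $\Psi[1]$. Replace $w$ by an even multiple such that $c_1(w)$ and $c_1(w')$ are classes of very ample line bundles over $\kappa$. The curves in the systems $|jc_1(w)|$ and $|jc_1(w')|$ have the same odd genus $g=hj^2+1$, where $h=a^2rs$.

Since $\Psi[1]$ is an equivalence, it identifies our open substack of $\mathfrak M(jw)$ with an open substack of $\mathfrak M(jw')$. For a Mukai vector of positive square and a general polarization, the semistable locus of the Quot scheme is normal and its quotient is irreducible [KLS, §§3–5]. Both stacks are therefore irreducible, and line bundles on smooth curves are dense in them.

We obtain a birational map $J^e\dashrightarrow J'^{e'}$ between the corresponding relative Picard schemes. It is defined over $\kappa$, because $\mathcal E$ is isomorphic to its conjugates. It preserves $\Omega$ up to sign by (F2). On rational points it satisfies $\operatorname{ob}(M')=\operatorname{ob}(M)+\alpha$, since descent cocycles multiply.

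After any embedding $\kappa\to K$, Lemma 4.2 shows that $\operatorname{vol}_K(F^{[g]})$ and $\operatorname{vol}_K(F'^{[g]})$ differ by a root of unity. Both are nonnegative real numbers, so they are equal. ∎

## 5. From Hilbert schemes back to the surface

Let $F$ be a K3 surface over a $p$-adic field $K_0$, with volume form $\omega$. A *smooth chart* over a finite extension $E$ is a smooth $\mathcal O_E$-scheme with nonempty special fibre whose generic fibre is an open subset of $F_E$.

**Definition 5.1.** The surface $F$ is *tame* if there are a finite tamely ramified extension $K_1/K_0$ and $t\in K_1^\times$ such that:

* (T1) $t\omega$ is regular on every smooth chart over every finite extension of $K_1$;
* (T2) $t\omega$ is a volume form on some smooth chart over $K_1$.

In §6 we show that this condition is automatic for large $p$.

**Theorem 5.2.** *Let $F,F'$ be derived equivalent tame K3 surfaces over $K_0$, with matched volume forms. Then $\operatorname{vol}_E(F)=\operatorname{vol}_E(F')$ for every finite extension $E/K_0$.*

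All extensions in this section lie in a fixed algebraic closure. We write $E_f$ for the unramified extension of $E$ of degree $f$.

**Lemma 5.3.** *Let $V$ be a smooth projective $K_0$-variety with a volume form, and fix $e$. Let $E/K_0$ have ramification index $e$ and residue field $\mathbb F_q$. Then there are $A\in\mathbb Z\cup\{-\infty\}$ and a permutation $\tau$ of a nonempty finite set such that*
$$\operatorname{vol}_{E_f}(V)=q^{fA}\bigl(\#\operatorname{Fix}(\tau^f)+O(q^{-f/2})\bigr)\qquad(f\geq1).$$
*There are finitely many possibilities for $(A,\tau)$, and the implied constant is independent of $E$ and $f$.*

*Proof.* Partition projective space according to the first coordinate of largest absolute value. This reduces us to subsets of unit polydiscs in affine charts.

In such a chart, cover $V$ by finitely many open sets $\{h_l\neq0\}$. On each of them we require that $V$ is cut out by a tuple $G_l$ of $c=\operatorname{codim}V$ equations, and that a fixed Jacobian minor is invertible. Write the form there as $\varphi_l\,dx/dG_l$.

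By the Nullstellensatz there is $N_0$ such that $\max_l|h_l|\ge|p^{N_0}|$ at all integral points of $V$ over $\overline K_0$. Partition further by the first $l$ with $|h_l|\ge|p^{N_0}|$. On this piece, the minor and $\varphi_l$ are bounded above and below by fixed powers of $|p|$.

By Hensel's lemma, for some $N$ independent of $E$, the volume of the piece is
$$|p|_E^{-Nc}\int|\varphi_l|_E\,dx.$$
The integral is over the integral points satisfying the partition conditions and $G_l\equiv0\pmod {p^N}$. The domain and the integrand depend only on $x$ modulo a fixed power of $p$.

Now use Witt coordinates with respect to a power basis of a uniformizer of $E$. We get
$$\operatorname{vol}_{E_f}(V)=\sum_jq^{fj}\,\#S_j(\mathbb F_{q^f}),$$
where the $S_j$ are constructible sets over $\mathbb F_q$. The range of $j$, the number of variables, and the number and degrees of the defining polynomials are bounded in terms of $V$, its volume form and $e$.

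Apply the Lang–Weil estimate. Take $A=\max(j+\dim S_j)$, and let $\tau$ be Frobenius acting on the geometric components that attain this maximum. If all $S_j$ are empty, take $A=-\infty$ and any fixed $\tau$. ∎

**Proof of Theorem 5.2.**

*Step 1: normalization.* Let $t,t'$ be the scalars of Definition 5.1 for $F,F'$. By symmetry assume $|t|\le|t'|$, where $|p|=p^{-1}$. Enlarge the field $K_1$ of $F$ by an unramified extension, so that the special fibre of the chart in (T2) has a geometrically irreducible component. Put $r=[K_1:K_0]$ and
$$a(E)=|t|^{[E:\mathbb Q_p]}\operatorname{vol}_E(F),\qquad b(E)=|t|^{[E:\mathbb Q_p]}\operatorname{vol}_E(F'),\qquad\delta=a-b.$$

A weak Néron model of $F_E$ gives
$$a(E_f)=\sum_i\#V_i(\mathbb F_{q^f})\,q^{-f(2+o_i)},$$
where the $V_i$ are the components of its special fibre. By (T1), all $o_i\ge0$. The same holds for $b$. This has two consequences.

* The numbers $a(E_f)$ and $b(E_f)$ are bounded in $f$. By Lemma 5.3, $a$ and $b$ are then bounded on the set of all fields of a given ramification index.
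* The function $f\mapsto\delta(E_f)$ is a finite linear combination of exponentials. So if $\delta(E)\ne0$, then $\limsup_f|\delta(E_f)|^{1/f}>0$.

*Step 2: the product formula.* For a finite extension $K/K_0$, put
$$\alpha_{e,f}(K)=\sum_Ea(E)\,|\operatorname{disc}(E/K)|_K,$$
where $E/K$ runs over the extensions with ramification index $e$ and residue degree $f$. Note that $\alpha_{e,ff'}(K)=\alpha_{e,f'}(K_f)$. Serre's mass formula [Se] says that
$$\sum_E|\operatorname{disc}(E/K)|_K=e\,q_K^{-f(e-1)}.\tag{5.1}$$

Put $u_g(K)=|t|^{g[K:\mathbb Q_p]}\operatorname{vol}_K(F^{[g]})$. We claim that
$$\sum_{g\ge0}u_g(K)\,T^g=\exp\Bigl(\sum_{e,f\ge1}\frac{\alpha_{e,f}(K)}{ef}\,T^{ef}\Bigr).\tag{5.2}$$
Up to measure zero, a $K$-point of $F^{[g]}$ is a subscheme isomorphic to $\operatorname{Spec}\mathcal A$ for an étale algebra $\mathcal A=\prod E_i$. The subschemes of this type form the quotient of a full-measure subset of $\prod F(E_i)$ by a free action of $\operatorname{Aut}\mathcal A$. Expand local coordinates in an integral basis of $\mathcal A$. Each of the two coordinates of $F$ then contributes a Jacobian $|\operatorname{disc}\mathcal A|_K^{1/2}$. So these subschemes contribute
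$$\frac{|\operatorname{disc}\mathcal A|_K}{\#\operatorname{Aut}\mathcal A}\prod_i a(E_i)$$
to $u_g(K)$. Summing over $\mathcal A$ gives (5.2).

Define $\beta_{e,f}$ and $u'_g$ in the same way for $F'$. Define $w_j\geq0$ by
$$\sum_jw_jT^j=\int_0^1\exp\Bigl(\sum_{e,f}\frac{z\alpha_{e,f}+(1-z)\beta_{e,f}}{ef}\,T^{ef}\Bigr)dz.$$
Differentiating the integrand in $z$ expresses $u_g-u_g'$ in terms of the $w_j$. Proposition 4.1 therefore gives, for every $K$ and every $g=hj^2+1$,
$$\sum_{ef\le g}\frac{\alpha_{e,f}-\beta_{e,f}}{ef}\,w_{g-ef}=0.\tag{5.3}$$
The term with $e=f=1$ is $\delta(K)w_{g-1}$. Assuming $\delta\not\equiv0$, we will choose fields $K$ for which this term cannot cancel.

*Step 3: an almost extremal sequence.* Consider sequences $\mathbf K=(K^{(i)})$ of finite extensions of $K_0$ with constant ramification index and residue cardinalities $q_i\to\infty$. Take all limits along a fixed nonprincipal ultrafilter. Data with finitely many possible values may then be treated as independent of $i$. For a sequence of real numbers $z=(z_i)$, put
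$$\deg z=\lim_i\frac{\log|z_i|}{\log q_i}.$$

Let $\gamma$ be the supremum of $\deg\delta(\mathbf K)$ over all such sequences. By Step 1, $-\infty<\gamma\le0$. Choose $\mathbf K$ with
$$\eta:=\deg\delta(\mathbf K)>\gamma-1/r.\tag{5.4}$$
Degrees now refer to this sequence. Apply Step 1 and the definition of $\gamma$ to the extensions that maximize $a$, $b$ or $|\delta|$ among those of type $(e,f)$. With (5.1), this gives
$$\deg\alpha_{e,f},\ \deg\beta_{e,f}\le-f(e-1),\qquad\deg(\alpha_{e,f}-\beta_{e,f})\le f(\gamma-e+1).\tag{5.5}$$

Let $A_e,A'_e$ be the exponents that Lemma 5.3 gives for $u_e,u'_e$ over $\mathbf K$, including the normalizing factor. Put
$$\rho=\max_{1\le e\le r}\ \max(A_e,A'_e)/e.$$
This number is unchanged if $\mathbf K$ is replaced by $\mathbf K_f$. It has three properties.

(a) *$\rho\ge-1+1/r$.* The compositum $E$ of $K^{(i)}$ and $K_1$ is tame over $K^{(i)}$, of some type $(e,f)$ with $e\le r$. So its discriminant has absolute value $q_i^{-f(e-1)}$. By (T2) and Lang–Weil, $a(E)$ is bounded away from zero. Since $u_e(\mathbf K_f)\geq\alpha_{e,f}(\mathbf K)/e$, we get $A_e\ge1-e$.

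(b) *$\deg\alpha_{e,f}$ and $\deg\beta_{e,f}$ are at most $ef\rho$.* For $e\le r$, use $\alpha_{e,f}(\mathbf K)\le e\,u_e(\mathbf K_f)$ and its analogue for $\beta$. For $e>r$, use (5.5) and (a).

(c) *Equality holds in (b) for some $(e_0,f_0)$ and for one of $\alpha,\beta$.* Suppose for instance that $A_e=e\rho$. For sufficiently divisible $f$, Lemma 5.3 gives $\deg u_e(\mathbf K_f)=ef\rho$. By (5.2), $u_e(\mathbf K_f)$ is a polynomial in the $\alpha_{e',ff'}(\mathbf K)$, homogeneous of weight $ef$ when these variables have weights $e'ff'$. So one of them attains its bound.

*Step 4: unramified extensions.* Put $\eta_f=\frac1f\deg\delta(\mathbf K_f)$, so that $\eta_f\le\rho$. We claim that, after replacing $\mathbf K$ by some $\mathbf K_{f_1}$ without decreasing $\eta$, the following holds:

(d) *For each $f\ge2$, either $f(\eta_f-\rho)<\eta-\rho$, or $\delta(\mathbf K_f)$ has the same sign as $\delta(\mathbf K)$.*

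Let $\eta^*=\sup_f\eta_f$. If $\eta^*<\rho$, choose $f_1$ with $\eta_{f_1}\ge\eta$ and $\eta_{f_1}-\rho>2(\eta^*-\rho)$. After the replacement, the first alternative always holds.

Suppose $\eta^*=\rho$. By Lemma 5.3, there is $\varepsilon>0$ such that
$$\delta(K^{(i)}_f)=q_i^{f\rho}\bigl(d_f+O(q_i^{-f\varepsilon})\bigr).$$
Here $d_f=\#\operatorname{Fix}(\tau^f)-\#\operatorname{Fix}(\tau'^f)$, and a term is omitted if its exponent is less than $\rho$. The integers $d_f$ are not all zero, and they depend only on $\gcd(f,N)$ for some $N$. Let $f_1$ be the largest divisor of $N$ with $d_{f_1}\ne0$. Then $d_{f_1f}\in\{0,d_{f_1}\}$ for all $f$. After the replacement $\eta=\rho$, and these two values give the two alternatives of (d).

*Step 5: the contradiction.* Choose $(e_0,f_0)$ as in (c) for the new sequence, and take $g=h(e_0f_0)^2+1$. By (b), $\deg w_j\le j\rho$ for all $j$. Since $e_0f_0$ divides $g-1$, positivity and (c) give $\deg w_{g-1}=(g-1)\rho$. So the $(1,1)$ term of (5.3) has degree exactly
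$$g\rho+(\eta-\rho).$$

For $e\ge2$, (5.5) shows that the $(e,f)$ term has degree at most
$$g\rho+f\bigl(\gamma-\rho-(e-1)(1+\rho)\bigr)<g\rho+f(\eta-\rho)\le g\rho+(\eta-\rho).$$
The strict inequality uses (a) and (5.4), and the last one uses $\eta\le\rho$.

For $f\geq2$, the $(1,f)$ term is $\delta(\mathbf K_f)w_{g-f}/f$, of degree at most $g\rho+f(\eta_f-\rho)$. By (d), either it has smaller degree than the $(1,1)$ term, or it has the same sign.

So the finite sum (5.3) cannot vanish. This contradiction proves $\delta\equiv0$. ∎

## 6. Families

In this section $k$ is a finitely generated field of characteristic zero and $S$ is a smooth integral $k$-variety. We say that a property holds for *almost all $p$-adic points* of $S$ if there are a dense open $S^0\subset S$ and a finitely generated ring $R\subset k$ with the following feature: the property holds for every embedding of $k$ in a $p$-adic field $K$ with $R\subset\mathcal O_K$, and every $s\in S^0(K)$.

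**Lemma 6.1.** *In a smooth projective family of K3 surfaces over $S$, the fibres over almost all $p$-adic points are tame.*

*Proof.* We use weak semistable reduction [AK], allowing a finite extension of $k$. It gives a smooth projective alteration $S_1$ of a compactification of $S$, and a projective birational model $\mathcal X\to S_1$ of the pulled-back family. This model is toroidal and flat, with reduced fibres.

Spread these data out over $R$, inverting all primes up to the degree of $S_1$ over $S$. Choose $S^0$ so that the alteration is finite étale over it and its preimage lies in the open stratum. We also require that the fibres of $\mathcal X$ over this preimage are normal and birational to the given ones.

A point of $S^0(K)$ then lifts to an $\mathcal O_{K_1}$-point of $S_1$ with $[K_1:K]<p$. The pullback $\mathcal X_1$ is proper and flat over $\mathcal O_{K_1}$. It has normal generic fibre and reduced special fibre, so it is normal. Let $\mathcal L$ be its line bundle of relative logarithmic $2$-forms. The form $\omega$ is a regular section of $\mathcal L$ on the generic fibre. Choose $t\in K_1^\times$ such that $t\omega$ is a regular section of $\mathcal L$ and generates it at some generic point $\xi$ of the special fibre.

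Let $O$ be the strict henselization of a smooth chart over $E\supset K_1$ at a generic point of its special fibre. By properness, $\operatorname{Spec}O$ maps to $\mathcal X_1$. Local sections of $\mathcal L$ pull back to $O$-linear combinations of forms $d\log x\wedge d\log y$ with $x,y\in\operatorname{Frac}(O)^\times$. Each of $x,y$ is a unit of $O$ times a power of a uniformizer of $E$, so these forms are regular. This proves (T1).

The scheme $\mathcal X_1$ is smooth at $\xi$. There regular forms are sections of $\mathcal L$, and the converse holds by the argument just given. So $t\omega$ is a volume form near $\xi$, which proves (T2). ∎

**Proposition 6.2.** *Let $\mathcal F,\mathcal F'\to S$ be smooth projective families with an $S$-linear equivalence and matched relative volume forms. Suppose the geometric fibres of $\mathcal F$ are K3 surfaces or abelian varieties. Then $\operatorname{vol}_K(\mathcal F_s)=\operatorname{vol}_K(\mathcal F'_s)$ for almost all $p$-adic points.*

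*Proof.* The fibres of $\mathcal F'$ are of the same kind, because the dimension, $h^{1,0}$ [PS] and triviality of the canonical bundle are preserved. The K3 case follows from Lemma 6.1 and Theorem 5.2.

In the abelian case, the fibres $F,F'$ are torsors under abelian varieties $A,A'$. By Rouquier's theorem [Ro], conjugation of kernels gives an isomorphism
$$A\times\hat A\cong A'\times\hat A'.\tag{6.1}$$

*Existence of points.* The kernel attached to a $K$-point $(x,M)$ of $A\times\hat A$ is defined over $K$ exactly when $\operatorname{ob}(M)=0$. By (F3), $F(K)\neq\emptyset$ if and only if all these kernels are defined over $K$. Conjugation by a kernel over $K$ preserves this condition. So either both volumes vanish, or $F\cong A$ and $F'\cong A'$.

*Néron volumes.* Let $\mu(A)$ be the volume of $A(K)$ for a Néron form. As in [GWZ], we have $\mu(A)=\mu(\hat A)$ whenever $A$ has a polarization $\lambda$ of degree prime to $p$. To see this, let $G=\ker\lambda$ and $c=\#(\hat A(K)/\lambda A(K))$. Then $\mu(\hat A)/\mu(A)=c/\#G(K)$. The Kummer sequence and Tate duality give $\#H^1(K,G)=c^2$. Self-duality of $G$ and the local Euler characteristic formula give $\#H^1(K,G)=(\#G(K))^2$. So $c=\#G(K)$.

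Such polarizations of $A$ and $A'$ exist at almost all $p$-adic points. Then (6.1) gives $\mu(A)^2=\mu(A')^2$, and so $\mu(A)=\mu(A')$.

*Comparison of forms.* By (6.1) over $k(S)$ and Poincaré reducibility, there is an isogeny $\varphi:A\to A'$ over a dense open subset of $S$. Write $\varphi^*\omega'=z\omega$, with $z$ a regular function on that subset. By (F2), $|z|^2=\deg\varphi$ at every complex point, so $z$ is locally constant.

At almost all $p$-adic points, $z$ and $\deg\varphi$ are therefore units, and $\varphi$ is étale on Néron models. So $\omega$ and $\omega'$ differ from Néron forms by scalars of the same absolute value. The volumes are thus equal. ∎

**Proof of Theorem D.** K3 surfaces with a polarization of degree at most $D$ occur in a family over a scheme of finite type over $\mathbb Q$. By Lemma 6.1 and Noetherian induction, they are all tame when $p$ is large. Theorem 5.2 then gives case 1.

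Suppose case 2 fails, with $F(K)\ne\emptyset$ and $F'(K)=\emptyset$. Spread out the pair and the equivalence over a $\mathbb Q$-variety $S$ whose generic point gives the original pair. Take $S^0$ as in Proposition 6.2, and consider the first-order sentence

> there is $s\in S^0$ such that $\mathcal F_s$ has a point and $\mathcal F'_s$ has none.

It holds in $\mathbb C((t))$. By the Ax–Kochen–Ershov theorem it holds in the maximal unramified extension of $\mathbb Q_p$ for all large $p$. It then holds in a finite subextension, which contradicts Proposition 6.2. ∎

## 7. Point counts and Hodge numbers

**Theorem 7.1.** *In Theorem C, suppose that the canonical cover of the general fibre of $f_X$ is a K3 surface or an abelian variety, possibly a point. Then the conclusions of Theorem B hold. In particular, they hold whenever the fibres have dimension at most $2$.*

*Proof.* Work over the finitely generated field $k$. Shrink $B^0$ so that it has a volume form $\zeta$. Put $\vartheta=\theta/\zeta^m$ and $\vartheta'=\theta'/\zeta^m$. By (F1), these are matched relative forms.

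*Passing to canonical covers.* Let $S=B^0\times\mathbb G_m$, with coordinate $u$ on the second factor. Let $\varpi:\mathcal F\to X^0\times\mathbb G_m$ be the étale cover defined by $\omega^m=u\vartheta$. It carries the tautological relative volume form $\omega$. Define $\varpi'$, $\mathcal F'$ and $\omega'$ in the same way.

The equivalence lifts to these covers, as in [BM]. Explicitly, let $Q$ be the relative kernel and $\mathcal N=\omega_{X^0/B^0}\otimes\omega_{Y^0/B^0}^{-1}$. Trivialize $\mathcal N^m$ by $\vartheta/\vartheta'$. The isomorphism $\sigma$ makes $Q$ a module over the finite étale algebra $\bigoplus_{i<m}\mathcal N^i$. So $Q$ is the direct image of a complex on the corresponding cover [Bal]. Pull this complex back to $\mathcal F\times_S\mathcal F'$.

The resulting functor $\tilde\Phi$ satisfies $\varpi'_*\tilde\Phi=\Phi\varpi_*$ and $\tilde\Phi\varpi^*=\varpi'^*\Phi$. By adjunction it is fully faithful on pullbacks. Pullbacks generate both categories, so $\tilde\Phi$ is an equivalence.

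The left and right adjoints of $\varpi_*$ have a unique identification for which the composite $\mathrm{id}\to\varpi_*\varpi^*\to\mathrm{id}$ is $m$. This identification determines how $\varpi^*$ commutes with Serre functors, and by uniqueness the equivalences respect it. So $\tilde\Phi$ matches $\varpi^*\vartheta$ with $\varpi'^*\vartheta'$. It therefore matches $\omega$ with $\omega'$ up to a root of unity.

Let $K$ be a $p$-adic field and $b\in B^0(K)$. Each point of $X_b(K)$ lifts to $\mathcal F_{b,u}(K)$ for exactly one class $u\in K^\times/K^{\times m}$. Hence
$$\int_{X_b(K)}|\vartheta|^{1/m}=\frac1{\#\mu_m(K)}\sum_{u\in K^\times/K^{\times m}}|u|_K^{-1/m}\operatorname{vol}_K(\mathcal F_{b,u},\omega).$$
For $b$ outside a proper closed subset, representatives $u$ can be chosen with $(b,u)$ in any given dense open subset of $S$. Proposition 6.2 now gives
$$\int_{X_b(K)}|\vartheta|^{1/m}=\int_{Y_b(K)}|\vartheta'|^{1/m}\tag{7.1}$$
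for almost all $p$-adic points of $B^0$.

*Integrating over the base.* Choose a ring $R$, smooth over $\mathbb Z$ with fraction field $k$, large enough for (7.1) and for the models required in (3.1). Any homomorphism $R\to\mathbb F_q$ lifts to an injection $R\to\mathcal O_K$, where $K$ is unramified with residue field $\mathbb F_q$. Indeed, the lifts form a $p$-adic polydisc, and each nonzero element of the countable ring $R$ vanishes on a nowhere dense subset of it.

Weil's formula for the canonical measure, (3.1) and Fubini's theorem give
$$\frac{\#X(\mathbb F_q)}{q^n}=\int_{X^0(K)}\frac{|\theta|^{1/m}}{\|\theta\|^{1/m}}=\int_{B^0(K)}\lambda(b)^{-1/m}\Bigl(\int_{X_b(K)}|\vartheta|^{1/m}\Bigr)|\zeta|.$$
The same formula holds for $Y$, with the same function $\lambda$. By (7.1), the point counts agree.

Katz's theorem [Kat] says that two complex varieties with such models and equal point counts have the same Hodge–Deligne polynomial. For smooth projective varieties this means equal Hodge numbers. ∎

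**Proof of Theorem B.** Let $d$ be the fibre dimension in Theorem C. By part 3 of that theorem, $c_1(X)^j=0$ for $j>\dim B$, and the Iitaka dimensions of $\pm K_X$ are at most $\dim B$. So in cases 1 and 2 we have $d\le2$.

In case 3, the canonical cover of a general fibre has at least $d-1$ independent holomorphic $1$-forms. They are parallel for a Ricci-flat Kähler metric, so they span a trivial direct summand of the cotangent bundle. The complement has rank at most one and trivial determinant. The cover therefore has trivial cotangent bundle and is an abelian variety.

In all three cases Theorem 7.1 applies. ∎

## 8. Fivefolds

When the base is small, a topological argument replaces integration.

**Proposition 8.1.** *If $\dim B\le2$ in Theorem C, then $c_1c_{n-1}(X)=c_1c_{n-1}(Y)$.*

*Proof.* Choose a resolution $\pi:\tilde X\to X$, an isomorphism over $X^0$, on which $f_X$ extends to a morphism $\tilde f:\tilde X\to B$. Do the same for $Y$. Let $\Gamma$ be the union of the curves in $B\setminus B^0$ on which $L$ has degree zero. It is a finite union because $\dim B\le2$.

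For $b\notin\Gamma$, put $X_b=\pi(\tilde f^{-1}(b))$, and define $Y_b$ likewise. We claim that
$$\pi^{-1}(X_b)=\tilde f^{-1}(b),\qquad W(X_b)=Y_b,\qquad W(Y_b)=X_b.\tag{8.1}$$
This is known for $b\in B^0$, so let $b\notin B^0$.

Let $T\subset X\setminus X^0$ be closed, connected and K-trivial. By Theorem C(3), $\tilde f(\pi^{-1}T)$ is a connected closed subset of $B\setminus B^0$ on whose curves $L$ has degree zero. If it contains $b$, it must therefore equal $\{b\}$. The same holds on $Y$.

Taking $T=X_b$ proves the first equality in (8.1). Next, $W(X_b)$ is connected and K-trivial by Lemma 3.1. It meets $Y_b$, because the closure of $W|_{B^0}$ in $\tilde X\times_B\tilde Y$ surjects onto $B$. So $W(X_b)\subset Y_b$. By symmetry $W(Y_b)\subset X_b$, and (8.1) follows.

The Mukai vectors of $P$ and of its inverse lift to even cohomology classes with support in $W$. By Riemann–Roch with supports [Fu, Ch. 18], their composite on $X\times X$ is the class of the diagonal in cohomology with support in $\Sigma_1$, and similarly on $Y\times Y$. By (8.1) they induce inverse, parity-preserving isomorphisms
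$$H^*_{X_b}(X,\mathbb Q)\cong H^*_{Y_b}(Y,\mathbb Q).$$
Alexander duality now gives $\chi(X_b)=\chi(Y_b)$ for all $b\notin\Gamma$.

Choose a $\mathbb Q$-valued constructible function $\psi$ on $\tilde X$ with $\pi_*\psi=1_X$. One exists by taking multisections over the strata of a stratification of $X$. Put $\varphi_X=\tilde f_*\psi$, and define $\varphi_Y$ likewise. By (8.1), $\varphi_X(b)=\chi(X_b)$ for $b\notin\Gamma$. Hence $\varphi_X-\varphi_Y$ is supported on $\Gamma$.

MacPherson's transformation $c_*$ commutes with proper direct images and sends $1_X$ to $c(T_X)\cap[X]$ [Mac]. The projection formula gives
$$c_1c_{n-1}(X)-c_1c_{n-1}(Y)=-\deg\bigl(L\cap c_*(\varphi_X-\varphi_Y)\bigr).$$
The right side vanishes, since $L$ has degree zero on every component of $\Gamma$. ∎

**Proof of Theorem A.** Apply Theorem C. If the fibres have dimension at most $2$, Theorem 7.1 gives the result.

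Otherwise $\dim B\le2$, and Proposition 8.1 gives $c_1c_4(X)=c_1c_4(Y)$. The Euler numbers $c_5$ also agree, by the invariance of Hochschild homology.

We now use two results of Abuaf.

* For derived equivalent fivefolds, the numbers $h^{1,0}$, $h^{3,0}$, $h^{4,0}$, $h^{5,0}$, $h^{4,1}$, $h^{2,1}$, $h^{3,2}$ agree, as do the sums $h^{2,0}+h^{3,1}$ and $h^{1,1}+h^{2,2}$ [Ab1, Theorem 2].
* The number $h^{2,0}$ is a derived invariant [Ab2, Theorem 1].

So the two Hodge diamonds can differ only by an integer $a$ in $h^{1,1}=h^{4,4}$ and by $-a$ in $h^{2,2}=h^{3,3}$.

As in the Calabi–Yau case of [Ab1], we conclude with the Libgober–Wood identity [LW]. For fivefolds it reads
$$\sum_{i,j}(-1)^{i+j}\binom i2h^{i,j}=\frac{c_1c_4+25c_5}{12}.$$
The right sides for $X$ and $Y$ are equal. The left sides differ by $(0+6-1-3)a=2a$. Hence $a=0$. ∎
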